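\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\title[Uniform twisted stability for complex braid groups]{Uniform twisted stability for complex braid groups and moments of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\GL}{\mathrm{GL}}
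\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dep}{\mathrm{dep}}

\begin{document}
\begin{abstract}
We prove homological stability for braid groups, and for the complex braid groups $B(de,e,n)$, with coefficients in the irreducible algebraic representations built from the Burau representation at any parameter $t\neq0,\pm1$. The stable range depends neither on the representation nor on $t$. We obtain it by resolving the ring of coinvariants over the Salvetti complex. As a consequence, over a fixed large finite field, we prove the moment conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith, with a power saving, for the characters of any order $m\ge3$ attached to squarefree polynomials of degree not divisible by $m$.
\end{abstract}
\maketitle

\section{Introduction}
This article studies the homology of braid groups and complex braid groups with twisted coefficients. With constant coefficients the stable picture is settled: Bianchi, Callegaro, Caputi and Salvatore \cite{BCCS} identify the quillenization of $B(de,e,\infty)$. Twisted coefficients are already implicit in their result. Indeed, $B(m,m,n)$ is the fundamental group of the universal superelliptic curve $y^m=f(z)$, with $f$ monic and squarefree of degree $n$. Its homology is therefore assembled from that of the braid group $\Br_n$ with coefficients in the homology of the fibre $\Sigma^m_n$; see \cite{Chen,CS}. In the introduction of \cite{CS}, Callegaro and Salvetti point to the next step:
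\begin{quote}
It would be natural to extend the computation to the homology of the braid group $\Br_n$ with coefficients in the symmetric powers of $H_1(\Sigma^d_n)$.
\end{quote}

The eigenspaces of $H_1(\Sigma_n^m;\bC)$ are reduced Burau representations at roots of unity $t$. For a fixed Schur functor of the Burau representation, stability follows from \cite{RWW}, in a range that deteriorates as the functor grows. For $t=-1$, Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} found a range independent of the functor. Combined with the work of Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW}, this proved the moment conjecture of \cite{CFKRS} for quadratic $L$-functions over $\bF_q(z)$ with $q$ large. Their argument rests on Borel's vanishing theorem for arithmetic groups. We treat every parameter $t\ne0,\pm1$, by an argument in which no arithmetic group appears.

\begin{notation}
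Fix $t\in\bC\setminus\{0,\pm1\}$ and let $U_n=\bC^n$ be the unreduced Burau representation at $t$. The standard generators of $\Br_n$ act with determinant $-t$. For integers $\lambda_1\ge\dots\ge\lambda_n$, let $U_\lambda$ be the irreducible representation of $\GL(U_n)$ of highest weight $\lambda$. The \emph{depth} of $\lambda$ is
\[
\dep(\lambda)=\min_{j\in\bZ,\ (-t)^j=1}\ \max\big(\#\{i:\lambda_i>j\},\ \#\{i:\lambda_i<j\}\big).
\]
For partitions $\alpha,\beta$ with at most $n$ parts in total, let $U_n[\alpha,\beta]$ be the module of traceless tensors in $S_\alpha(U_n)\otimes S_\beta(U_n^*)$. It is irreducible of highest weight $(\alpha_1,\alpha_2,\dots,0,\dots,-\beta_2,-\beta_1)$, and the splitting $U_{n+1}=U_n\oplus\bC$ embeds it in $U_{n+1}[\alpha,\beta]$. The group $B(de,e,n)$ acts on these modules through its projection to $\Br_n=B(1,1,n)$.
\end{notation}

\begin{athm}\label{thm:A}
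Let $d,e\ge1$ and $G_n=B(de,e,n)$.
\begin{enumerate}
\item If $\dep(\lambda)>10i+7$, then $H_i(G_n;U_\lambda)=0$.
\item If $n\ge20(i+1)$ and $\alpha,\beta$ have at most $n/2$ parts each, then
\[
H_i(G_n;U_n[\alpha,\beta])\longrightarrow H_i(G_{n+1};U_{n+1}[\alpha,\beta])
\]
is an isomorphism.
\end{enumerate}
\end{athm}

Our main application is arithmetic. Let $m\ge3$, let $q\equiv1\bmod m$ be a prime power, and let $\psi$ be a character of $\bF_q^\times$ of order $m$, with $\psi(0)=0$. For monic $f,g\in\bF_q[z]$ put
\[
\chi_f(g)=\psi\Big(\prod_{g(\xi)=0}f(\xi)\Big),\qquad L_f(x)=\sum_{g\text{ monic}}\chi_f(g)\,(xq^{-1/2})^{\deg g},
\]
with roots counted with multiplicity. Thus $L_f(1)=L(\frac12,\chi_f)$. We write $\bE_n$ for the average over monic squarefree $f$ of degree $n$, and we always assume $m\nmid n$.

\begin{athm}\label{thm:B}
Let $r\ge1$ and fix $q\ge2^{640r(r+1)}$. As $n\to\infty$,
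\[
\bE_n\,|L(\tfrac12,\chi_f)|^{2r}\ \sim\ a_r\prod_{j=0}^{r-1}\frac{j!}{(j+r)!}\cdot n^{r^2},
\]
where $a_r=A(1,\dots,1;1,\dots,1)>0$ is the Euler product below, in $r+r$ variables.
\end{athm}

Theorem \ref{thm:B} follows from Theorem \ref{thm:C}, which also gives all shifts and all lower order terms.

\begin{notation}
By Weil's theorem, $L_f(x)=\det(1-x\Theta_f)$ for a unitary matrix $\Theta_f$ of size $n-1$. Let $N$ be the order of $-\exp(2\pi i/m)$. The number $\varepsilon_n=(\det\Theta_f)^N$ does not depend on $f$; see Lemma \ref{lem:trace}. For two finite lists of variables $x,y$ and a monic irreducible $P$, put $|P|=q^{\deg P}$, $X_i=x_i^{\deg P}|P|^{-1/2}$ and $Y_j=y_j^{\deg P}|P|^{-1/2}$. Define
\begin{align*}
Z(x;y)&=\prod_P\frac1{1+|P|^{-1}}\bigg(\frac1{|P|}+\frac1m\sum_{\omega^m=1}\prod_i\frac1{1-\omega X_i}\prod_j\frac1{1-\bar\omega Y_j}\bigg),\\
A(x;y)&=Z(x;y)\prod_{i,j}(1-x_iy_j).
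\end{align*}
For $|x_i|,|y_j|\le q^{1/7}$, the factor of $Z$ at $P$ is $1+\sum X_iY_j+O(|P|^{-15/14})$, because $m\ge3$. Since $1-x_iy_j=\prod_P(1-X_iY_j)$, the function $A$ is holomorphic and bounded on this polydisc.
\end{notation}

\begin{athm}\label{thm:C}
Let $k\ge1$ and $s\in\bZ$, and fix $q\ge2^{160k(k+2)}$. Uniformly for $|z_1|=\dots=|z_k|=1$,
\begin{multline*}
\bE_n\Big[(\det\Theta_f)^{-s}\prod_{i=1}^kL_f(z_i)\Big]\\
=\sum_{\substack{J\subseteq\{1,\dots,k\}\\|J|\equiv s\bmod N}}\varepsilon_n^{(|J|-s)/N}\prod_{j\in J}(-z_j)^{n-1}\,Z\big((z_i)_{i\notin J};(z_j^{-1})_{j\in J}\big)+O\big(q^{-n/(160k)}\big).
\end{multline*}
The sum has removable singularities where two of the $z_i$ coincide. The implied constant depends only on $q$, $m$ and $k$.
\end{athm}

For $|z|=1$ we have $\overline{L_f(z)}=(-z)^{1-n}(\det\Theta_f)^{-1}L_f(z)$, so Theorem \ref{thm:C} covers all mixed moments. The terms with $|J|=s$ form the familiar unitary main term. The others occur because the $N$th power of the root number does not oscillate, and the recipe of \cite{CFKRS} retains such terms. To our knowledge, for $m\ge3$ and fixed $q$, asymptotic formulas were previously available only for low moments; see for instance \cite{DFL}.

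\begin{remark}
The complex $K$ of Section \ref{sec:resolution} and its null-homotopy are due to Ellenberg, Venkatesh and Westerland \cite{EVW}, in the setting of Hurwitz spaces. The description of the Salvetti complex as a cobar construction is dual to that of \cite{ETW}. The induction proving Theorem \ref{thm:A} is modelled on \cite{MPPRW}, where the braid groups are compared with arithmetic groups. The new step is to compare them instead with the ring of coinvariants. This ring depends only on the Zariski closure of the monodromy, and classical invariant theory supplies the exactness that is needed. The expansion of moments into irreducible characters follows \cite{Sawin,BDPW}. Unlike \cite{BDPW}, we do not compute the stable groups; Theorem \ref{thm:C} does not require them.
\end{remark}

\subsection*{Conventions}
Modules are complex vector spaces with a left action, and $M_G$ denotes coinvariants. A $\GL_n$-module is a direct sum of finite-dimensional algebraic representations. The shift $[p]$ raises homological degree by $p$. For a vector $x$ and a covector $\xi$, we write $x\otimes\xi$ for the endomorphism $u\mapsto\xi(u)x$.

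\section{Preliminaries and background}

\subsection{Complex braid groups and Salvetti complexes}
Let $\Conf_n$ be the space of unordered configurations of $n$ points in $\bC$, and let
\[
\Conf_n(e)=\{(\{z_1,\dots,z_n\},y)\in\Conf_n\times\bC\mid y^e=z_1\cdots z_n\}.
\]
This smooth variety is a classifying space for $B(e,e,n)$. Its open subset $\{y\ne0\}$ is a classifying space for $B(de,e,n)$ for every $d\ge2$; see \cite[\S2.1]{BCCS}. The projection to $\Br_n$ forgets $y$. Stabilization adds a point far out on the positive real axis.

The homology of an Artin group of finite type with coefficients in $M$ is computed by the Salvetti complex \cite{Sal}. It has one copy of $M$ in degree $|T|$ for every subset $T$ of the standard generators, and it is natural for inclusions of standard parabolic subgroups. For the braid group we denote it by $C_*(\Br_n;M)$.

\begin{lemma}\label{lem:reduction}
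Let $M$ be a $\Br_n$-module. The homology $H_*(B(de,e,n);M)$ is that of a complex built by finitely many extensions from complexes $C_*(\Br_{n-p};M)[p']$ with $0\le p\le p'$, where $\Br_{n-p}$ braids the last $n-p$ strands.

If $M^+$ is a $\Br_{n+1}$-module and $M\to M^+$ is $\Br_n$-equivariant, the cone of the stabilization map is built in the same way from the cones of
\[
C_*(\Br_{n-p};M)[p']\to C_*(\Br_{n+1-p};M^+)[p'],
\]
the source being zero for $p=n+1$.
\end{lemma}
\begin{proof}
The fundamental group of $\Conf_n(\bC^*)$ is the Artin group of type $B_n$, with generators $\tau,\sigma_1,\dots,\sigma_{n-1}$. As in \cite{CM}, filter its Salvetti complex by the largest $p$ such that $T$ contains the first $p$ generators. For any module $M'$ the $p$th quotient is $C_*(\Br_{n-p};M')[p]$. For $d\ge2$ we conclude by Shapiro's lemma, taking $M'=M\otimes\bC[\bZ/e]$, where the $\sigma_i$ act trivially on the second factor.

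For $d=1$, the hypersurface $\{y=0\}$ in $\Conf_n(e)$ is smooth and isomorphic to $\Conf_{n-1}(\bC^*)$. By the Thom isomorphism, the chains of $\Conf_n(e)$ relative to $\{y\neq0\}$ are the chains of this hypersurface shifted by $2$. These are built from the complexes $C_*(\Br_{n-1-p};M)[p+2]$. Stabilization preserves the filtrations, the hypersurface, its complement and its normal orientation, which gives the second statement.
\end{proof}

\subsection{The Burau representation and its coinvariants}
Let $b_1,\dots,b_n$ be the standard basis of $U_n$. The action is given by
\[
\sigma_i=1-a_i\otimes a_i^\vee,\qquad a_i=b_i-b_{i+1},\qquad a_i^\vee=tb_i^*-b_{i+1}^*.
\]
We have $a_i^\vee(a_i)=1+t$, $a_i^\vee(a_{i+1})=-1$ and $a_{i+1}^\vee(a_i)=-t$, and all other pairings vanish. The vector $v=\sum t^{i-1}b_i$ and the covector $\phi=\sum b_i^*$ are invariant. The $a_i$ form a basis of the reduced Burau representation $V_n=\ker\phi$, and the $a_i^\vee$ form a basis of $V_n'=v^\perp$. If $t^n\ne1$, then $U_n=V_n\oplus\bC v$.

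Let $\Gamma_n\subset\SL(U_n)$ be the stabilizer of $(v,\phi)$. For $n\ge3$ it is $\SL_{n-1}$ if $\phi(v)\neq0$, and an extension of $\SL_{n-2}$ by a unipotent group otherwise. In both cases it is connected, and its Lie algebra consists of the traceless elements of $V_n\otimes V'_n$. Density statements like the following are well known; compare \cite{McM,Ven}. We give a proof because we need a bound independent of $t$.

\begin{proposition}\label{prop:density}
For $n\ge8$, the Zariski closure of the image of $\Br_n$ in $\GL(U_n)$ contains $\Gamma_n$.
\end{proposition}
\begin{proof}
Let $\fg_n\subseteq V_n\otimes V_n'$ be the Lie algebra of the closure.

We first show that the image of $\Br_6$ is infinite, so that $\fg_6\ne0$. If it is finite, then $t$ is a root of unity. The norm of $1-t$ is a nonzero integer, so after Galois conjugation we may assume $|1-t|\ge1$, that is, $|1+t|^2\le3$. Choose an invariant positive definite Hermitian form. The Gram matrix of the unit vectors along $a_1,\dots,a_5$ is tridiagonal, and its off-diagonal entries have squared modulus $t/(1+t)^2=|1+t|^{-2}\ge1/3$. Its least eigenvalue is $1-2\cos(\pi/6)/|1+t|\le0$, a contradiction.

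The images of the elements of $\fg_6$ span a nonzero submodule of $V_6$. If the last nonzero coordinate of a vector $u$ in the basis $(a_i)$ is the $i$th, with $i\le4$, then $\sigma_{i+1}u-u$ is a nonzero multiple of $a_{i+1}$. So this submodule contains a vector involving $a_5$. Hence there is $X\in\fg_6\subseteq\fg_n$ such that $\eta=a_6^\vee\circ X$ is a nonzero element of $\langle a_1^\vee,\dots,a_5^\vee\rangle$.

Let $\pi=a_6\otimes a_6^\vee/(1+t)$. The eigenvalues $1,-t,-t^{-1}$ of $\mathrm{Ad}(\sigma_6)$ are distinct, so the component $\pi X(1-\pi)$ lies in $\fg_n$. It is a nonzero multiple of $a_6\otimes\xi'$, where $\xi'=\eta\circ(1-\pi)$ is nonzero and vanishes on $a_6$ and on $b_n$. Conjugating by an element of $\Br_7$ that takes $\sigma_6$ to $\sigma_1$, we find a nonzero $\xi$ with $\xi(b_n)=0$ in
\[
\Xi=\{\xi\in V_n'\mid\xi(a_1)=0,\ a_1\otimes\xi\in\fg_n\}.
\]

The subspace $\Xi$ is stable under the centralizer of $\sigma_1$, which contains $\sigma_3,\dots,\sigma_{n-1}$ and $\sigma_2\sigma_1^2\sigma_2$. If $\xi(a_j)=0$ for all $j\ge3$, then $\xi$ is a multiple of $b_1^*+b_2^*$, contradicting $\xi(v)=0$. So $\xi(a_j)\neq0$ for some $j\ge3$, and $\xi-\xi\sigma_j=\xi(a_j)a_j^\vee$ shows that $a_j^\vee\in\Xi$. Repeating this gives $a_3^\vee,\dots,a_{n-1}^\vee\in\Xi$. The coefficient of $a_1^\vee$ in $a_3^\vee\circ\sigma_2\sigma_1^2\sigma_2$ is $t^2(1-t)\ne0$. Thus $\dim\Xi=n-2$, and $\Xi$ is the whole annihilator of $a_1$ in $V_n'$.

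By conjugation, $\fg_n$ contains $a_i\otimes\xi$ whenever $\xi\in V_n'$ and $\xi(a_i)=0$. So it contains the kernel of the map $V_n\otimes V_n'\to\bC^{n-1}$ sending $\sum a_i\otimes\xi_i$ to $(\xi_i(a_i))_i$. Since $v,a_i,a_{i+1}$ are independent, we can choose $\xi,\eta\in V_n'$ with $\xi(a_i)=\eta(a_{i+1})=0$ and $\xi(a_{i+1})=\eta(a_i)=1$. The bracket $[a_i\otimes\xi,a_{i+1}\otimes\eta]$ maps to the difference of the $i$th and $(i+1)$st basis vectors. Hence $\fg_n$ contains all traceless elements.
\end{proof}

\begin{definition}
For $l\ge0$ let $W=W_l=\Sym(\bC^l\oplus\bC^l)$. We identify
\[
W^{\otimes n}=\Sym\big((U_n\oplus U_n^*)\otimes\bC^l\big).
\]
Then $\sigma_i$ acts only on the factors $i$ and $i+1$, so $W$ is a braided vector space. Put $S_n=(W^{\otimes n})_{\Br_n}$. Concatenation makes $S=\bigoplus_nS_n$ a graded ring. We write $u\in S_1=W$ for the constant polynomial $1$.
\end{definition}

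By the Cauchy formula, $S_\alpha(U_n)\otimes S_\beta(U_n^*)$ is a direct summand of $W_l^{\otimes n}$ when $\alpha,\beta$ have at most $l$ parts each. If $(-t)^j=1$, then $\det^j$ is trivial on $\Br_n$. So if $\dep(\lambda)\le l$, the $\Br_n$-module $U_\lambda$ is a direct summand of $W_l^{\otimes n}$.

\begin{lemma}\label{lem:coinvariants}
Let $n\ge8$.
\begin{enumerate}
\item If $(U_\lambda)_{\Br_n}\ne0$, then $\dep(\lambda)\le1$.
\item If $n\ge l+2$, left and right multiplication by $u$ are bijections $S_n\to S_{n+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q=\{(v',\phi')\in U_n\times U_n^*\mid\phi'(v')=\phi(v)\}$. This hypersurface is normal. The $\SL_n$-orbit of $(v,\phi)$ is the open subset where $v'\ne0$ and $\phi'\neq0$, whose complement has codimension at least $2$. Hence $\cO(\SL_n/\Gamma_n)=\cO(Q)$.

(1) A nonzero $\Br_n$-invariant functional on $U_\lambda$ is $\Gamma_n$-invariant by Proposition \ref{prop:density}. It therefore gives an $\SL_n$-equivariant embedding $U_\lambda\to\cO(Q)$, under which it becomes evaluation at $(v,\phi)$. The $\GL_n$-module $\cO(Q)$ is a quotient of $\Sym(U_n)\otimes\Sym(U_n^*)$, so its constituents have highest weights $\nu=(a,0,\dots,0,-b)$. Distinct such weights remain distinct for $\SL_n$. Hence the image is a $\GL_n$-submodule $U_\nu$, and $U_\lambda=U_\nu\otimes\det^j$ for some $j$. Evaluation at $(v,\phi)$ is $\Br_n$-invariant on $U_\nu$, which forces $(-t)^j=1$.

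(2) The graded dual of $S_n$ is the ring of $\Br_n$-invariant polynomial functions of $l$ vectors $x_i$ and $l$ covectors $\xi_j$. Write $X$ for the space of these. Since $l+1<n$, the first and second fundamental theorems of invariant theory say that the $\SL_n$-invariants of $l+1$ vectors and $l+1$ covectors form a polynomial ring on the pairings. As $\SL_n$ is reductive, it follows that
\[
\cO(X)^{\Gamma_n}=\cO(X\times Q)^{\SL_n}
\]
is the polynomial ring on the functions $\xi_j(x_i)$, $\phi(x_i)$ and $\xi_j(v)$. These are $\Br_n$-invariant, so by Proposition \ref{prop:density} this ring is $\cO(X)^{\Br_n}$. Multiplication by $u$ is dual to restriction along one of the two inclusions $U_n\subset U_{n+1}$. Restriction takes each generator to the corresponding generator, up to a factor $t$.
\end{proof}

\begin{lemma}\label{lem:branching}
If $U_\mu$ occurs in the restriction of $U_\lambda$ from $\GL_n$ to $\GL_{n-c}$, then $\dep(\lambda)\le\dep(\mu)+c$.
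\end{lemma}
\begin{proof}
The branching rule gives $\lambda_i\ge\mu_i\ge\lambda_{i+c}$. So $\lambda$ has at most $c$ more entries than $\mu$ on either side of any given integer.
\end{proof}

\section{Setting up the resolution}\label{sec:resolution}
In this section we compare the homology of a braid group with its coinvariants. The difference is measured by the following complex, and we show that it is exact in a range independent of the coefficients.

\begin{definition}
Let $M$ be a $\Br_n$-module. For $0\le p\le n$ put $r=n-p$ and $K_p(M)=M_{\Br_r}$, where $\Br_r$ braids the first $r$ strands. The differential $K_p(M)\to K_{p-1}(M)$ is induced by
\[
\partial=\sum_{i=0}^{p-1}(-1)^i\sigma_{r+1}\cdots\sigma_{r+i}.
\]
\end{definition}
The terms of $\partial^2$ cancel in pairs, because $\sigma_{r+1}$ acts trivially modulo $\Br_{r+2}$.

\begin{lemma}\label{lem:null}
Let $M^+$ be a $\Br_{n+1}$-module, and let $\iota\colon M\to M^+$ satisfy $\iota\sigma_i=\sigma_{i+1}\iota$. Then the induced chain map $\iota\colon K(M)\to K(M^+)$ is zero on homology.
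\end{lemma}
\begin{proof}
The braid $\gamma=\sigma_n^{-1}\cdots\sigma_1^{-1}$ satisfies $\gamma\sigma_{i+1}=\sigma_i\gamma$. So $h=\gamma\iota$ is $\Br_n$-equivariant and defines a map $K_p(M)\to K_{p+1}(M^+)$. In
\[
\partial h=\sum_{i=0}^p(-1)^i\sigma_{r+1}\cdots\sigma_{r+i}\,\gamma\iota
\]
the terms with $i<p$ add up to $h\partial$. The last term is $(-1)^p\sigma_r^{-1}\cdots\sigma_1^{-1}\iota$, which equals $(-1)^p\iota$ modulo $\Br_{r+1}$. Thus $\partial h-h\partial=(-1)^p\iota$.
\end{proof}

\begin{proposition}\label{prop:exact}
Let $n\ge1$ and let $M$ be a $\GL(U_n)$-module. If $H_p(K(M))\ne0$, then $p\ge2$ and $n\le10(p-1)$.
\end{proposition}
\begin{proof}
The map $K_1\to K_0$ is the projection $M_{\Br_{n-1}}\to M_{\Br_n}$. It is bijective for $n=1$. For $n\ge2$ its kernel is the image of $\partial=1-\sigma_{n-1}$. So $H_0=H_1=0$.

Now let $p\ge2$ and $n>10(p-1)$, and put $r=n-p$. Then $r-1\ge\max(8,p+3)$. We may assume that $M=U_\lambda$ and $K_p(M)\ne0$. Lemmas \ref{lem:coinvariants}(1) and \ref{lem:branching} give $\dep(\lambda)\le p+1$. So $M$ is a direct summand of $W^{\otimes n}$ with $W=W_{p+1}$, and it suffices to treat $M=W^{\otimes n}$.

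Let $\iota\colon W^{\otimes n}\to W^{\otimes(n+1)}$ insert $u$ on the left. We have
\[
K_p(M)=S_r\otimes W^{\otimes p},\qquad K_{p+1}(M)=S_{r-1}\otimes W^{\otimes(p+1)}.
\]
By Lemma \ref{lem:coinvariants}(2), $\iota$ is bijective in degrees $p$ and $p+1$, hence injective on $H_p$. By Lemma \ref{lem:null} it is zero on $H_p$. Therefore $H_p(K(M))=0$.
\end{proof}

\begin{proposition}\label{prop:filtration}
For every $\GL(U_n)$-module $M$ there is a filtered complex $F_0\subseteq\dots\subseteq F_n=D(M)$ with the following properties.
\begin{enumerate}
\item $F_0=C_*(\Br_n;M)$, and $D(M)$ is quasi-isomorphic to $M_{\Br_n}$ placed in degree $0$.
\item If $M=\bigoplus M'\otimes M''$ as a module over $\GL_c\times\GL_{n-c}$, then
\[
F_c/F_{c-1}\cong\bigoplus K(M')\otimes C_*(\Br_{n-c};M'').
\]
\item Inserting $u$ on the right gives a filtered map $D(W^{\otimes n})\to D(W^{\otimes(n+1)})$. It induces right multiplication by $u$ on $S$, and the stabilization map on the second factors in \textup{(2)}.
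\end{enumerate}
\end{proposition}
\begin{proof}
We begin with $M=W^{\otimes n}$, treating all $n$ together; we call $n$ the rank. Let $C=\bigoplus_pW^{\otimes p}$, with $W^{\otimes p}$ in rank and degree $p$. It is a coalgebra under
\[
\Delta_{a,b}=\sum_w(-1)^{\ell(w)}\widetilde w\colon\ W^{\otimes(a+b)}\to W^{\otimes a}\otimes W^{\otimes b}.
\]
Here $w$ runs over the shortest representatives of the cosets $(\mathfrak S_a\times\mathfrak S_b)w$ in $\mathfrak S_{a+b}$, and $\widetilde w$ is its positive lift. The cobar construction $R=\Omega C$ has, in rank $n$, one copy of $W^{\otimes n}$ for every composition of $n$. Its differential splits one part by means of some $\Delta_{a,b}$. This is precisely the Salvetti complex $C_*(\Br_n;W^{\otimes n})$; see \cite{Sal,ETW}. In particular $H_0(R)=S$, and $S$ is a right $R$-module.

Form the two-sided twisted tensor product $D=S\otimes C\otimes R$. For any connected graded coalgebra, the twisted tensor product $C\otimes\Omega C$ is quasi-isomorphic to the ground field \cite[\S2.2]{LV}. Filtering by the rank of the factor $S$ then shows that the augmentation $D\to S$ is a quasi-isomorphism.

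Let $F_c$ be the part of $D$ in which $S\otimes C$ has rank at most $c$. Then $F_0=R$. The part of the differential that moves a piece of $C$ into $R$ lowers this filtration. The part that moves a piece of $C$ into $S$ involves only
\[
\Delta_{1,p-1}=\sum_{i=0}^{p-1}(-1)^i\sigma_1\cdots\sigma_i,
\]
because $S$ is concentrated in degree $0$. Up to a sign depending on $p$, this is the differential of $K$. Hence $F_c/F_{c-1}\cong K(W^{\otimes c})\otimes R$. Right multiplication by $u\in R$ gives (3).

In rank $n$, the complex $D$ is a direct sum of spaces $(W^{\otimes n})_{\Br_r}$, and its differential is given by elements of $\bC[\Br_n]$. The same formulas therefore define $D(M)$, with properties (1) and (2), for every direct summand $M$ of $W^{\otimes n}$. Every $U_\lambda$ is such a summand when $l\ge n$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
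(1) We first treat $\Br_n$. We show by induction on $i$, for all $n$ at once, that $H_i(\Br_n;U_\lambda)\ne0$ implies $\dep(\lambda)\le10i+7$. For $i=0$ this is Lemma \ref{lem:coinvariants}(1) if $n\ge8$, and follows from $\dep(\lambda)\le n$ otherwise.

Let $i\ge1$. Since $H_i(D(U_\lambda))=0$, the group $H_{i+1}(D(U_\lambda)/F_0)$ surjects onto $H_i(\Br_n;U_\lambda)$ and is therefore nonzero. By Proposition \ref{prop:filtration} there are $c\ge1$, an integer $p$, and a constituent $M'\otimes U_\mu$ of $U_\lambda$ with
\[
H_p(K(M'))\otimes H_{i+1-p}(\Br_{n-c};U_\mu)\ne0.
\]
Proposition \ref{prop:exact} gives $p\ge2$ and $c\le10(p-1)$. By induction and Lemma \ref{lem:branching},
\[
\dep(\lambda)\le10(i+1-p)+7+10(p-1)=10i+7.
\]
For general $G_n$, if $H_i(G_n;U_\lambda)\ne0$, then Lemma \ref{lem:reduction} gives $H_{i-p'}(\Br_{n-p};U_\lambda)\neq0$ for some $p\le p'$. Hence $\dep(\lambda)\le10(i-p')+7+p\le10i+7$.

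(2) Let $l$ be the larger of the numbers of parts of $\alpha$ and $\beta$. Since $l\le n/2$, the highest weights of $U_n[\alpha,\beta]$ and $U_{n+1}[\alpha,\beta]$ both have depth $l$. If $l>10i+7$, both groups vanish by (1). So assume $l\le10i+7$, and put $W=W_l$ and $r_0=\max(8,l+2)\le10i+9$.

Let $\overline R_n$ be the cone of $C_*(\Br_{n-1};W^{\otimes(n-1)})\to C_*(\Br_n;W^{\otimes n})$. We claim that
\begin{equation}\label{eq:cone}
H_j(\overline R_n)=0\quad\text{for }n>10j+r_0.
\end{equation}
For $n>r_0$, the cone of $D(W^{\otimes(n-1)})\to D(W^{\otimes n})$ is acyclic by Lemma \ref{lem:coinvariants}(2). It is filtered, with bottom term $\overline R_n$ and further quotients $K(W^{\otimes c})\otimes\overline R_{n-c}$. So if $H_j(\overline R_n)\ne0$, then $H_{j+1-p}(\overline R_{n-c})\neq0$ for some $p\ge2$ and $c\le10(p-1)$. By induction on $j$ we get $n-c\le10(j+1-p)+r_0$, which proves \eqref{eq:cone}.

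By Lemma \ref{lem:reduction}, the same vanishing holds for the cone formed with $G_{n-1}\to G_n$. Since $n+1>10(i+1)+r_0$, the map
\[
H_i(G_n;W^{\otimes n})\to H_i(G_{n+1};W^{\otimes(n+1)})
\]
is an isomorphism. The same then holds for the summands $S_{\alpha_0}(U_n)\otimes S_{\beta_0}(U_n^*)$, for all partitions $\alpha_0,\beta_0$ with at most $l$ parts. The module $U_n[\alpha,\beta]$ is the kernel of the contraction map from one such module to a finite sum of others, and contractions commute with stabilization. Maps of $\GL_n$-modules split, so homology commutes with taking this kernel. The statement follows.
\end{proof}

Two estimates are needed for Theorem \ref{thm:C}. The first converts Theorem \ref{thm:A} into cancellation. From now on $t$ is a primitive $m$th root of unity, so $(-t)^j=1$ if and only if $N\mid j$. For a dominant $\mu\in\bZ^{n-1}$, let $V_\mu$ be the irreducible representation of $\GL(V_n)$ of highest weight $\mu$, with character $s_\mu$.

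\begin{lemma}\label{lem:trace}
Let $n\ge2$ and $m\nmid n$. Then $(\det\Theta_f)^N$ is independent of $f$, and
\[
|\bE_n\,s_\mu(\Theta_f)|\le2^n\dim V_\mu\cdot q^{-(\dep(\mu)-7)/20}.
\]
\end{lemma}
\begin{proof}
Regard $\Conf_n$ as the scheme of monic squarefree polynomials over the Witt vectors of $\bF_q$. Choose a prime $\ell\nmid q$ and identify $\overline{\mathbb Q}_\ell$ with $\bC$. The smooth projective models of the curves $y^m=f(z)$ form a smooth proper family. An eigenspace of $\mu_m$ in their first cohomology is a lisse sheaf $\cV$ of rank $n-1$. On the special fibre, after a twist by $q^{-1/2}$, it is pure of weight $0$ with Frobenius classes $\Theta_f$. Over $\bC$ its monodromy is the reduced Burau representation at a primitive $m$th root of unity, or its dual \cite[\S5]{McM}. Depth is invariant under duality, so we may take it to be $V_n$. Let $\cV_\mu$ be the sheaf associated with $\cV$ and $\mu$.

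The ordered configuration space is the complement of a relative normal crossings divisor in a smooth proper scheme; see \cite[\S7]{EVW}. The generic characteristic is $0$, so $\cV_\mu$ is tame along this divisor by Abhyankar's lemma. Its cohomology therefore agrees on the two geometric fibres \cite[Th.\ finitude, Appendice]{SGA}. Taking $\mathfrak S_n$-invariants and applying Poincar\'e duality gives
\[
\dim H_c^{2n-i}(\Conf_{n,\overline{\bF}_q};\cV_\mu)=\dim H_i(\Br_n;V_\mu).
\]
For $i=0$ this shows that $(\det\cV)^{\otimes N}$ is geometrically constant, which is the first assertion.

Since $U_n=V_n\oplus\bC$, the module $V_\mu$ is a summand of $U_\lambda$ for $\lambda=(\mu,\mu_{n-1})$, and $\dep(\lambda)\ge\dep(\mu)$. By Theorem \ref{thm:A}, the groups above vanish unless $i\ge(\dep(\mu)-7)/10$. The Salvetti complex bounds their total dimension by $2^{n-1}\dim V_\mu$. By Deligne's theorem \cite{Del}, the Frobenius eigenvalues on $H_c^{2n-i}$ have modulus at most $q^{n-i/2}$. We conclude by the Grothendieck--Lefschetz trace formula, as there are $q^n-q^{n-1}\ge q^n/2$ polynomials $f$.
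\end{proof}

The second estimate is classical. Put
\[
\Phi_f(x;y)=\prod_i\det(1-x_i\Theta_f)\prod_j\det(1-y_j\Theta_f^{-1}).
\]

\begin{lemma}\label{lem:short}
Let $q\ge16$ and $n\ge2$. In the power series $\bE_n\Phi_f-Z$, every coefficient of total degree $b$ has modulus at most $2^{n+b+1}q^{(b-n)/2}$.
\end{lemma}
\begin{proof}
A coefficient of $\Phi_f$ of total degree $b$ is $q^{-b/2}$ times a sum of $q^b$ terms $\rho(f)=\chi_f(g)\overline{\chi_f(g')}$, with $\deg gg'=b$. Each $\rho$ is a Dirichlet character modulo $gg'$, and it is principal exactly when $g/g'$ is an $m$th power. Put $\delta_\rho=\prod_{P\mid gg'}(1+|P|^{-1})^{-1}$ if $\rho$ is principal, and $\delta_\rho=0$ otherwise. Replacing each $\rho(f)$ by $\delta_\rho$ turns $\Phi_f$ into $Z$, as one checks on Euler factors. So it suffices to show that $|\bE_n\rho-\delta_\rho|\le2^{n+b+1}q^{-n/2}$.

Consider the sum of $\rho(f)w^{\deg f}$ over squarefree monic $f$, on the circle $|w|=\frac12q^{-1/2}$. If $\rho$ is not principal, it equals $L(w,\rho)\prod_P(1-\rho(P)^2w^{2\deg P})$. By Weil's theorem this is bounded by $\frac43(\frac32)^b$. If $\rho$ is principal, it equals
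\[
\frac{1-qw^2}{1-qw}\prod_{P\mid gg'}(1+w^{\deg P})^{-1}.
\]
This is bounded by $\frac54\cdot2^b$ on the circle, and its only pole inside contributes $(q^n-q^{n-1})\delta_\rho$ to the $n$th coefficient. Cauchy's estimate gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We may assume that $n$ is large. Put $n'=n-1$ and $\Delta(z)=\prod_{i<j}(z_i-z_j)$. Call $J$ admissible if $|J|\equiv s\bmod N$. For such $J$ define
\begin{gather*}
w_J=\varepsilon_n^{(|J|-s)/N}\Delta(z)\prod_{j\in J}(-z_j)^{n'},\qquad M_J=w_J\,Z(z_{J^c};z_J^{-1}),\\
\Psi_f=\Delta(z)(\det\Theta_f)^{-s}\prod_iL_f(z_i).
\end{gather*}
We compare the Laurent coefficients of $\bE_n\Psi_f$ and $\sum_JM_J$. Let $c_J\in\bZ^k$ be $n'$ times the indicator vector of $J$, and let $\|\cdot\|$ be the $\ell^1$ norm.

The factors $1-z_i/z_j$ divide $\Delta$. So $M_J$ is the product of $A(z_{J^c};z_J^{-1})$ with a polynomial whose exponents lie within $O(1)$ of $c_J$ and whose coefficients are $O(1)$. It is holomorphic for $q^{-1/7}<|z_i|<q^{1/7}$, and by Cauchy's estimate
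\begin{equation}\label{eq:decay}
[z^a]\,M_J=O\big(q^{-\|a-c_J\|/7}\big)\qquad(a\in\bZ^k).
\end{equation}
The sum of the $M_J$ is alternating, hence divisible by $\Delta$. This proves that the singularities of the main term are removable.

Suppose first that $\|a-c_J\|\le n/4$ for some admissible $J$, which is then unique. The identity $\det(1-z\Theta)=(-z)^{n'}\det\Theta\cdot\det(1-z^{-1}\Theta^{-1})$ gives $\Psi_f=w_J\Phi_f(z_{J^c};z_J^{-1})$. So the coefficient of $z^a$ in $\bE_n\Psi_f-M_J$ is a combination of at most $k!$ coefficients of $\bE_n\Phi_f-Z$, each of total degree at most $n/4+k^2$. By Lemma \ref{lem:short},
\begin{equation}\label{eq:near}
[z^a]\,(\bE_n\Psi_f-M_J)=O\big(2^{5n/4}q^{-3n/8}\big).
\end{equation}

Suppose next that $\|a-c_J\|>n/4$ for all admissible $J$. By the dual Cauchy identity,
\[
\Psi_f=(\det\Theta_f)^{-s}\sum_\lambda(-1)^{|\lambda|}s_\lambda(\Theta_f)\det\big(z_i^{\lambda'_j+k-j}\big)_{i,j},
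\]
where $\lambda$ has at most $n'$ rows and $k$ columns, and $\lambda'$ is its transpose. Thus $[z^a]\Psi_f$ vanishes unless $a$ is a rearrangement of $(\lambda'_j+k-j)_j$ for some $\lambda$. In that case it equals $\pm s_\mu(\Theta_f)$ with $\mu=\lambda-(s,\dots,s)$, and $\dim V_\mu\le2^{kn}$.

Let $l=\dep(\mu)$. If $l<n'$, there is $h\equiv s\bmod N$ with $0\le h\le k$ such that $\lambda$ has at most $l$ entries on either side of $h$. Then $\lambda'_j\ge n'-l$ for $j\le h$, and $\lambda'_j\le l$ for $j>h$. So $\|a-c_J\|\le kl+k^2$ for some $J$ of size $h$, and $l>n/(4k)-k$. This inequality also holds if $l\geq n'$. By Lemma \ref{lem:trace},
\begin{equation}\label{eq:far}
[z^a]\,\bE_n\Psi_f=O\big(2^{(k+1)n}q^{-n/(80k)}\big).
\end{equation}

Define $\theta>1$ by $\theta^{2k^2}=3/2$, and consider the region $\theta^{-i}\le|z_i|\le\theta^i$. There $|z^a|\le\theta^{k\|a\|}$. Only $O(n^k)$ exponents contribute to \eqref{eq:near} and \eqref{eq:far}, and each has $|z^a|=O((3/2)^n)$. By \eqref{eq:decay}, the terms of $M_J$ with $\|a-c_J\|>n/4$ add up to $O((3/2)^nq^{-n/32})$. On this region we therefore have
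\[
\bE_n\Psi_f-\sum_JM_J=O\big(2^{(k+2)n}q^{-n/(80k)}\big)=O\big(q^{-n/(160k)}\big).
\]
On its distinguished boundary the $|z_i|$ are pairwise distinct, so $|\Delta|$ is bounded below there. Dividing by $\Delta$ and applying the maximum principle finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Theorem \ref{thm:C} with $k=2r$, $s=r$ and all $z_i=1$. Its left-hand side is $(-1)^{rn'}\bE_n|L_f(1)|^{2r}$, where $n'=n-1$.

Fix an admissible size $h$, and expand $A(x;y)=\sum c_{\alpha\beta}s_\alpha(x)s_\beta(y)$ in $k-h$ and $h$ variables. The coefficients decay exponentially. By Weyl's character formula,
\[
\sum_{|J|=h}\ \prod_{j\in J}z_j^{n'}\,Z(z_{J^c};z_J^{-1})=\sum_{\alpha,\beta}c_{\alpha\beta}\,s_{(n'-\beta_h,\dots,n'-\beta_1,\alpha_1,\dots,\alpha_{k-h})}(z),
\]
where Schur functions are defined for all integer vectors as quotients of alternants. By Weyl's dimension formula, the value at $z=(1,\dots,1)$ is
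\[
\sum_{\alpha,\beta}c_{\alpha\beta}\,s_\alpha(1)s_\beta(1)\prod_{i\le h,\ j\le k-h}\frac{n'-\beta_i-\alpha_j+i+j-1}{i+j-1}.
\]
This is a polynomial in $n$ of degree at most $h(2r-h)$, which is less than $r^2$ unless $h=r$. For $h=r$ it enters the main term with the sign $(-1)^{rn'}$, and the coefficient of $n^{r^2}$ is
\[
a_r\prod_{i,j\le r}\frac1{i+j-1}=a_r\prod_{j=0}^{r-1}\frac{j!}{(j+r)!}.
\]
Finally, $a_r$ is an absolutely convergent product of positive factors, so $a_r>0$.
\end{proof}

\section{A conjectural range}
We have not optimized the constant $10$ in Theorem \ref{thm:A}(1), but it cannot be lowered below $3$. If $t$ is a primitive cube root of unity, the determinant representation of $\Br_{3i}$ has depth $3i$, and $H_i(\Br_{3i};\det)\ne0$ by \cite{DPS}. We conjecture that $3$ is the correct slope: there should be an absolute constant $c$ such that $H_i(\Br_n;U_\lambda)=0$ whenever $\dep(\lambda)>3i+c$. Our argument does not prove this. Any improvement of the slope would lower the bound on $q$ in Theorem \ref{thm:C}.

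\end{document}
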